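\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Holomorphic forms on Hurwitz spaces]{Holomorphic forms on Hurwitz spaces\\ with a fixed monodromy group}
\author{Claude}
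\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hurwitz spaces of every sufficiently large non-abelian finite simple group have components whose geometric genus grows exponentially with the number of branch points. We also find the asymptotics of the arithmetic genus of these spaces.
\end{abstract}

\maketitle

\section{Introduction}

The Hurwitz space $H_b(G)$ parametrizes connected Galois covers of a rational curve with group $G$ and $b$ unordered branch points. Its rational points govern the regular inverse Galois problem (see \cite{FV}, \cite{De}). The known results for a fixed group and growing $b$ show Hurwitz spaces behaving like rational varieties. For simply branched covers of degree at most $5$ they are unirational \cite{AC}, and their Chow rings are largely understood \cite{PV}, \cite{CL}. For general groups their homology in low degrees stabilizes \cite{EVW}, \cite{LL}. In the other direction, Farkas and Mullane \cite{FM} proved positivity results for the canonical class when the branch points are ordered, or when the degree is large compared with the genus.

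This leaves a basic question. If $G$ is fixed and $b$ is large, are the components of $H_b(G)$ unirational, or do they at least have finite-dimensional Chow groups and compactifications with cohomology of Tate type? We show that the answer to each part is no for all but finitely many non-abelian simple groups.

Our main result is Theorem \ref{main}. Its hypotheses say that products of random elements of $G$ equidistribute quickly, and they are spelled out in Section \ref{sec:main}. For a large simple group $G$ the theorem gives
\[
\chi(\Hb_b(G),\cO)\sim(-1)^{b-3}A\,b^{-7/2}\rho^{\,b}\qquad(b\to\infty),
\]
where $A>0$. As $|G|$ grows, $|G|/\rho$ tends to $1-J_0(j_{1,1})=1.4027\ldots$, with $j_{1,1}$ the first positive zero of the Bessel function $J_1$. The theorem also gives, for every large $b$, a component of $H_b(G)$ of geometric genus at least $(0.7|G|)^b$. We have not computed how large $G$ must be, and transpositions in a symmetric group do not satisfy our hypotheses.

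The proof applies Kawasaki's Riemann--Roch formula to the orbifold $[\M_{0,b}/S_b]$. We sort its strata into heads and stems, as Givental and Tonita \cite{GT} did for stable maps to manifolds and Tonita and Tseng \cite{TT} did for orbifold targets. The resulting recursion turns out to be a small perturbation of a scalar equation, which we solve in Section \ref{sec:model}. The perturbation is controlled in Section \ref{sec:proof}, where a vanishing theorem then converts Euler characteristics into a bound for the geometric genus.

We work over $\C$. The letter $C$ and the constants implied by $O(\cdot)$ are absolute, unless they carry a subscript.

\section{Preparatory materials}

\subsection{Hurwitz spaces}
Let $G$ be a finite group and $c\subset G\setminus\{1\}$ a non-empty union of conjugacy classes. The mapping class group of the sphere with $b$ marked points acts on
\[
\{(g_1,\dots,g_b)\in c^b: g_1\cdots g_b=1\}/\text{conjugation}.
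\]
This defines an $S_b$-equivariant finite \'etale cover of $M_{0,b}$. Let $\pi:N_b\to\M_{0,b}$ be the normalization of $\M_{0,b}$ in this cover. We write $\Hb_b(G,c)$ for the union of the components of $N_b/S_b$ on which the $g_i$ generate $G$, and $H_b(G,c)$ for its interior. We omit $c$ when $c=G\setminus\{1\}$. In the same way $\Hb_b(G,c;c_1,c_2)$ is defined over $\M_{0,b+2}/S_b$, with two further labelled points $p_1,p_2$ whose monodromies lie in unions of classes $c_1,c_2$.

All these varieties have quotient singularities. Hence their numbers $h^i(\cO)$ count the holomorphic $i$-forms on any resolution. The geometric genus $p_g$ is the last of these numbers, summed over the components.

The bundle $\cE=\pi_*\cO$ is Deligne's canonical extension of the local system $\pi_*\C$. Its residue $\alpha_I$ along a boundary divisor $D_I$ is semisimple, with eigenvalues in $[0,1)$.

\subsection{The fusion algebra}
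By a \emph{module} we mean a finite-dimensional representation $X$ of $G$ with a grading $X=\bigoplus_{g\in G}X_g$ such that $hX_g=X_{hgh^{-1}}$. Modules form a semisimple braided category, with braiding $x\otimes y\mapsto gy\otimes x$ and twist $\theta x=gx$ for $x\in X_g$. The module $V=\C[c]$ has trivial twist, and the fibre of $\pi_*\C$ is $\Hom(\one,V^{\otimes b})$.

Let $K$ be the complexified Grothendieck ring of modules. A module with an endomorphism $f$ has a class and a character
\[
[X,f]=\sum_{a\text{ simple}}\tr(f\,|\Hom(a,X))\,a\in K,\qquad
\chi_{[X,f]}(g,h)=\tr(hf\,|\,X_g),
\]
the latter defined for commuting $g,h$. We give $K$ the norm and the bilinear form
\[
\|x\|^2=|G|\sum_{gh=hg}|\chi_x(g,h)|^2,\qquad (X,X')=|G|^2\dim\Hom(\one,X\otimes X').
\]
The simple modules are orthogonal and have norm $|G|$. The homomorphisms $\lambda:K\to\C$ are indexed by a conjugacy class $h^G$ and an irreducible character $\phi$ of the centralizer $C_G(h)$:
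\[
\lambda(x)=\sum_{g\in C_G(h)}\chi_x(g,h)\frac{\phi(g)}{\phi(1)},\qquad d_\lambda:=|h^G|\,\phi(1).
\]
Plancherel's formula on the centralizers gives
\begin{equation}\label{plancherel}
\|x\|^2=\sum_\lambda d_\lambda^2|\lambda(x)|^2,\qquad (x,y)=\sum_\lambda d_\lambda^2\lambda(x)\lambda(y).
\end{equation}
The pair $h=1$, $\phi=1$ gives the dimension. Let $\omega$ be the corresponding idempotent. We write $x=x^0\omega+x^\perp$, where $x^0=\dim x$ and $x^\perp$ lies in the ideal $K^\perp=\ker(\dim)$.

Write $\theta^{\pm1}=e^{2\pi i\alpha}$ with $0\le\alpha<1$, choosing the sign so that $\alpha$ agrees with the residues of $\cE$. A function $f$ on $[0,1]$ defines an operator $f(\alpha)$ on $K$. It is diagonal in the basis of simple modules, so its norm is at most $\sup|f|$. Put $o(G)=|G|^{-1}\sum_g 1/\ord(g)$. Then
\begin{equation}\label{equi}
\Big|\big(f(\alpha)\omega\big)^0-\int_0^1f\Big|\le o(G)\operatorname{Var}(f).
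\end{equation}
Indeed, $|G|^2\omega$ is the class of the regular module. On its part of degree $g$, the twist acts as $g$ does on $\C[G]$. So $(f(\alpha)\omega)^0$ is an average of Riemann sums with mesh $1/\ord(g)$.

\subsection{Kawasaki Riemann--Roch in logarithmic form}
Let $\sigma$ be a finite order automorphism of a vector bundle $W$, acting trivially on the base. Put
\[
\td_\sigma(W)=\prod_{\eta=1}\frac{\nu}{e^\nu-1}\ \prod_{\eta\ne1}\frac1{1-\eta e^\nu},
\]
where $\nu$ runs over the Chern roots of the $\eta$-eigenbundle. Suppose that $\sigma$ cyclically permutes $a$ line bundles of class $\nu$, and that $\sigma^a$ acts on them by $\zeta$. For their sum, $\td_\sigma$ equals
\begin{equation}\label{cyclic}
\frac{\nu}{e^{a\nu}-1}\quad\text{if }\zeta=1,\qquad\qquad\frac1{1-\zeta e^{a\nu}}\quad\text{if }\zeta\ne1.
\end{equation}

Let $\sigma\in S_n$. A \emph{stratum} of $\sigma$ is the closure $Z$ of a component of the fixed locus of $\sigma$ in the interior of a boundary stratum $S\subset\M_{0,n}$. We allow $S=\M_{0,n}$. Put $\td(Z)=\td_\sigma(\Omega_S(\log)|_Z)$.

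Let $o$ be a $\sigma$-orbit, of length $a$, of boundary divisors $D_I\supset S$; equivalently, an orbit of nodes. Let $\zeta$ be the eigenvalue of $\sigma^a$ on the conormal line of $D_I$, and let $\psi,\psi'$ be the cotangent classes at the node. With $D=-a(\psi+\psi')$ put
\begin{equation}\label{edge}
E_o=\frac{e^{-\alpha_ID}}{1-\zeta e^{-D}}-\frac{\delta_{\zeta,1}}{D}.
\end{equation}
This is a power series in $D$.

\begin{proposition}\label{krr}
Let $\cE$ be the canonical extension of a $\sigma$-equivariant local system on $M_{0,n}$ with finite monodromy. Then
\[
\sum_i(-1)^i\tr\big(\sigma\,|\,H^i(\M_{0,n},\cE)\big)=\sum_Z\int_Z\td(Z)\,\tr\Big(\sigma\prod_oE_o\Big),
\]
where the last trace is taken on a fibre of $\cE$ over $Z$. The same holds if the residues are chosen in $(0,1]$ along a $\sigma$-stable set of boundary divisors.
\end{proposition}

\begin{proof}
Let $F$ be a component of the fixed locus of $\sigma$, and $S$ the smallest boundary stratum containing it. By the holomorphic Lefschetz formula \cite{BFQ}, $F$ contributes $\int_F\td_\sigma(\Omega_{\M_{0,n}})\operatorname{ch}_\sigma(\cE)$. The Atiyah class of $\cE$ is represented by the residues of its connection \cite[Appendix B]{EV}, compatibly with $\sigma$. Restricting to $F$ gives
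\[
\operatorname{ch}_\sigma(\cE)=\tr\Big(\sigma\exp\big(-\textstyle\sum_I\alpha_I[D_I]\big)\Big).
\]
Here the coefficient of a monomial in the $[D_I]$ is computed on the intersection of those $D_I$ with $F$. Since $\sigma$ permutes the $\alpha_I$, only joint eigenspaces on which $\alpha_I$ is constant along each orbit contribute.

An orbit of divisors containing $F$ has $\zeta\neq1$ and yields $E_o$, by \eqref{cyclic}. For the remaining orbits we use
\[
[\Omega_S]=[\Omega_S(\log)]+\sum_{D_I\not\supset S}\big([\cO(-D_I)]-[\cO]\big).
\]
If such an orbit meets $F$, then $\zeta=1$, and its members cut out the same smooth divisor on $F$. By \eqref{cyclic} it yields
\[
\frac{De^{-\alpha_ID}}{1-e^{-D}}=1+a\,[F\cap D_I]\,E_o .
\]
On $F\cap D_I$, the logarithmic cotangent bundles of $S$ and of $S\cap\bigcap_{I\in o}D_I$ differ by $a$ trivial line bundles, permuted cyclically. Their $\td_\sigma$ is $1/a$, which cancels the factor $a$. Expanding the product over orbits gives the sum over the strata $Z\subset F$.
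\end{proof}

Averaging over $\sigma\in S_b$ computes $\chi(N_b/S_b,\cO)$.

\subsection{The strata}\label{sec:strata}
The general curve of a stratum has a unique automorphism $\gamma$ inducing $\sigma$. We adapt the terms of \cite{GT}, \cite{TT} as follows. A \emph{head} is an irreducible component on which $\gamma$ is the identity. A \emph{stem} is a connected component of the union of the other irreducible components.

Suppose that there is a head. A nontrivial rotation has two fixed points, so the $\gamma$-invariant components of a stem form a chain which starts at a head. If the chain ends at a second head, we call the stem \emph{open}. Otherwise it ends at a smooth point, marked or not, and we call the stem \emph{closed}.

A \emph{rooted curve} is a stable curve with $k$ marked points and one more, the root, which is fixed by $\gamma$. Choose tangent vectors at the root and at the branches of the nodes. Plumbing, and removing a neighbourhood of the root, gives a disc with $k$ marked points and a base point on the boundary. Its $G$-covers with local monodromies in $c$, trivialized at the base point, are an orthonormal basis of a module $X\cong V^{\otimes k}$.

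When a tangent vector turns through an angle $2\pi s$, we correct the parallel transport by $e^{\mp2\pi is\alpha}$, so that a full turn acts trivially. This makes $X$ independent of the choices. It is also the usual description of a fibre of the canonical extension by nearby flat sections. Thus $\gamma$ acts unitarily on $X$, and the gluing of covers gives the following rules.

\begin{enumerate}
\item[(G1)] Cut a curve at a node whose branches are preserved by $\gamma$. The fibre of $\cE$ is $\Hom(\one,X_1\otimes X_2)$, with the product action. The same holds at a fixed marked point, with $X_2=V$.
\item[(G2)] If the root lies on a head, then $X$ is the tensor product of the modules at the other special points of that head, with the product action.
\item[(G3)] Suppose that $\gamma$ rotates the component of the root with order $m\ge2$. Then $X=A\otimes B^{\otimes m}$, where $A$ is the module at the other fixed point and $B$ collects one point of each free orbit. Up to a function of $\alpha$ of modulus one, $\gamma$ is a tensor product of unitary automorphisms of the factors, followed by the braid $r$ of the rotation.
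\end{enumerate}

\begin{lemma}\label{trace}
In the situation of \textup{(G3)}, fix endomorphisms $f_1,\dots,f_m$ of $B$. Then
\[
[A,f]\longmapsto[A\otimes B^{\otimes m},\,r\circ(f\otimes f_1\otimes\dots\otimes f_m)]
\]
is a linear operator on $K$ of norm at most $\dim B\cdot\prod\|f_i\|$.
\end{lemma}

\begin{proof}
Let $W$ be the mapping torus of the rotation on an annulus with $m$ punctures. It is the complement in $T^2\times[0,1]$ of an essential simple closed curve on the middle torus. So $\pi_1(W)$ is generated by the group of either boundary torus together with a suitable meridian $\mu$ of that curve.

Evaluate the character of the right side at $(g,h)$. The multidegrees that contribute correspond to the homomorphisms $\varphi:\pi_1(W)\to G$ which restrict to $(g,h)$ on the outer torus. The contribution of $\varphi$ is the value of $\chi_{[A,f]}$ on the inner torus, times the trace of a map which permutes $m$ graded pieces of $B$ cyclically. The latter is a trace on a single piece, so it is at most $\dim B_{\varphi(\mu)}\prod\|f_i\|$ in absolute value.

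Thus the operator is given by a matrix indexed by commuting pairs. Since $\varphi$ is determined by $\varphi(\mu)$ and its restriction to one torus, the absolute row and column sums are at most $\dim B\prod\|f_i\|$. Schur's test finishes the proof.
\end{proof}

Expand the factors $E_o$ in cotangent classes. The contribution of $Z$ becomes a sum of terms
\[
\int_Z\td(Z)\cdot(\text{monomial})\ \cdot\ \tr\Big(\gamma\prod_of_o(\alpha_o)\Big).
\]
Let $\mass(Z)$ be the sum of the numbers $|\int_Z\td(Z)\cdot(\text{monomial})|\cdot\prod_o\sup_{[0,1]}|f_o|$.

We may also treat the root, and one more fixed marked point, as nodes joined to heads, with formal cotangent classes $z,z'$ on the heads. We then include their factors \eqref{edge} and write $\mass_{ij}(Z)$ for the mass of the coefficient of $z^iz'^j$.

\begin{lemma}\label{mass}
Let $S_k$ act on $\M_{0,k+1}$ or on $\M_{0,k+2}$, where $k\geq1$. Then
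\[
\frac1{k!}\sum_{\sigma\in S_k}\sum_Z\mass(Z)\le C^k,\qquad
\frac1{k!}\sum_{\sigma\in S_k}\sum_Z\mass_{ij}(Z)\le C^k(Ck)^{i+j}.
\]
\end{lemma}

The group $G$ plays no part in this lemma. It is proved in Appendix \ref{app:mass}.

\section{The contribution of the heads}\label{sec:model}

For $x(z)=\sum x_iz^i$ with coefficients in a commutative algebra, put $\hat x(w)=\sum x_iw^i/i!$. Put also
\[
\Psi(w)=\sum_{i\ge1}\frac{w^i}{i!^2}=J_0(2\sqrt{-w})-1,\qquad
Y_j(x,u)=\int_0^u\frac{w^j}{j!}\big(\hat x(w)-\Psi(w)\big)\,dw .
\]

\begin{proposition}\label{head}
Let $u=x_0+\cdots$ be the formal solution of $\Psi(u)=\hat x(u)$. Then
\[
\sum_{n\ge2}\frac1{n!}\int_{\M_{0,n+1}}\td_1(\Omega(\log))\,\psi_0^j\prod_{i=1}^nx(\psi_i)=Y_j(x,u).
\]
\end{proposition}

\begin{proof}
Adding a marked point changes $\Omega(\log)$ by the new cotangent line, and $\kappa_m$ by the $m$-th power of its class. By induction, $\kappa_m$ is the $m$-th power sum of the Chern roots of $\Omega(\log)$ for $m\geq 1$. So $\td_1(\Omega(\log))=\exp\sum s_m\kappa_m$, where $\exp\sum s_mz^m=z/(e^z-1)$.

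By \cite{KMZ}, inserting this class is the same as adding
\[
z\big(1-e^{-\sum s_mz^m}\big)=z+1-e^z
\]
to $x(z)$. For an input $\mathbf t$ without $\kappa$-classes, the one-point function is $\int_0^u(\hat{\mathbf t}(w)-w)\,w^j\,dw/j!$, where $u=\hat{\mathbf t}(u)$; see \cite{DW}. In our case $\hat{\mathbf t}(w)-w=\hat x(w)-\Psi(w)$.
\end{proof}

The shift $1-e^z$ is the dilaton shift of fake quantum K-theory \cite{GT}. A similar Bessel equation governs Weil--Petersson volumes \cite{KMZ}.

Let $\tau_0=1-J_0(j_{1,1})=1.4027\ldots$ and $w_*=-j_{1,1}^2/4=-3.67\ldots$. Let $\Omega_0$ be the bidisc $\{|t|<2,\ |w|<5\}$.

\begin{lemma}\label{transfer}
Let $\Phi=t-\Psi(w)+O(\eps)$ and $g=w+O(\eps)$ be holomorphic on $\Omega_0$, with $\Phi(0,0)=0$ and $\eps$ small. Let $w(t)$ be the solution of $\Phi=0$ with $w(0)=0$. Then
\[
[t^b]\,g(t,w(t))\sim(-1)^{b-1}A\,b^{-3/2}\tau^{-b}.
\]
Here $\tau\in\C$ depends only on $\Phi$. As $\eps\to0$ we have $\tau\to\tau_0$, and $A$ tends to a positive absolute constant.
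\end{lemma}

\begin{proof}
Let $w_0(t)$ be the inverse of $\Psi$ near $0$. We have $\Psi'(w)=\prod_n(1+4w/j_{1,n}^2)$, where $j_{1,n}$ are the positive zeros of $J_1$. Hence $\varphi(s)=-w_0(-s)$ satisfies $\varphi'=\prod(1-4\varphi/j_{1,n}^2)^{-1}$, and all its coefficients of positive degree are positive. On $[0,\tau_0)$ it is analytic and increases to $|w_*|$.

By Pringsheim's theorem, $w_0$ converges on $|t|\le\tau_0$, and there $|w_0(t)|<|w_*|$ unless $t=-\tau_0$. Since $\Psi'$ has no zero in $|w|<|w_*|$, the point $-\tau_0$ is the only singularity on the circle. It is a square root singularity, because $\Psi''(w_*)>0$.

Near $(-\tau_0,w_*)$ the curve $\Phi=0$ is the graph of a function $t(w)=\Psi(w)+O(\eps)$. This function has exactly one critical point there, and it is nondegenerate. Let $-\tau$ be the critical value. Over a small disc $U$ about $-\tau_0$, this part of the curve is a double cover branched at $-\tau$.

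Choose a smaller concentric disc $U'$, and then $\eta>0$ so small that $\{|t|\le\tau_0+\eta\}\setminus U'$ is simply connected and $w_0$ is holomorphic near it. For small $\eps$, the implicit function theorem continues $w(t)$ to this set, with $w=w_0+O(\eps)$. Therefore $g(t,w(t))$ is holomorphic in the disc $|t|<\tau_0+\eta$ slit radially from $-\tau$. Near $-\tau$ it is a convergent series in $\sqrt{1+t/\tau}$, whose linear coefficient tends to $\sqrt{2\tau_0/\Psi''(w_*)}$. Now apply singularity analysis \cite[Chapter VI]{FS}.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Statements}

\begin{definition}
A nontrivial finite group $G$ is \emph{$\eps$-generic} if its centre is trivial, its nontrivial irreducible representations have dimension at least $1/\eps$, and $o(G)\le\eps$. A union of classes $c$ is \emph{$\eps$-mixing} if the element $v=[\C[c]]/|c|$ of $K$ satisfies
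\[
\|v^2-\omega\|\le\eps,\qquad\|v\|\le\eps|c|.
\]
\end{definition}

\begin{theorem}\label{main}
Let $\eps>0$ be sufficiently small, let $G$ be $\eps$-generic, and let $c$ be $\eps$-mixing. There is a number $\tau=\tau(G,c)>0$, which tends to $\tau_0$ uniformly as $\eps\to0$, with the following properties.
\begin{enumerate}
\item For some $A>0$, as $b\to\infty$,
\[
\chi(\Hb_b(G,c),\cO)\sim(-1)^{b-3}A\,b^{-7/2}(|c|/\tau)^b .
\]
\item Let $c_1,c_2$ be $\eps$-mixing, with $|c_1|,|c_2|\le|c|$. For some $A'>0$ and all large $b$,
\[
p_g(\Hb_b(G,c;c_1,c_2))\ge A'\,b^{-3/2}(|c|/\tau)^b .
\]
\end{enumerate}
\end{theorem}

The next proposition, proved in Appendix \ref{app:groups}, supplies examples.

\begin{proposition}\label{groups}
Fix $\eps,\delta>0$. Let $G$ be a non-abelian finite simple group of sufficiently large order. Then $G$ is $\eps$-generic, and every $c$ with $|c|\ge\delta|G|$ is $\eps$-mixing. If $G=\mathrm{SL}_2(2^k)$, then every nontrivial conjugacy class of elements of odd order is $\eps$-mixing as well.
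\end{proposition}

\subsection{Some applications}
Taking $c=G\setminus\{1\}$ in Theorem \ref{main}(1) gives the asymptotic formula of the introduction.

\begin{corollary}
Let $G$ be a non-abelian finite simple group of sufficiently large order. For every large $b$, the space $H_b(G)$ has an irreducible component $H$ with
\[
p_g(\Hb)\ge(0.7\,|G|)^b .
\]
In particular $H$ is not uniruled, the cohomology of its smooth projective models is not of Tate type, and $\mathrm{CH}_0(H)\otimes\mathbb Q$ is infinite-dimensional.
\end{corollary}

\begin{proof}
A class of size greater than $|G|/500$ consists of elements of order less than $500$. There is no such class once $o(G)$ is small. So we can divide $G\setminus\{1\}$ into unions of classes $c,c_1,c_2$ with $|G|/500\le|c_i|\le|G|/250$ and $|c|\ge0.99|G|$. Then $|c|/\tau>0.705|G|$ for large $G$. Since the three sets are disjoint, $\Hb_{b-2}(G,c;c_1,c_2)$ is a union of components of $\Hb_b(G)$.

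By Theorem \ref{main}(2), it remains to bound the number of components. Order the elements of $G$. A braid move can carry any entry of a tuple to the left unchanged, so the lexicographically least tuple in a braid orbit is sorted. Hence there are at most $(b+1)^{|G|}$ components.

For the last assertion, the rational zero-cycles of a smooth projective variety with $p_g>0$ are not supported on any proper closed subset \cite{BS}.
\end{proof}

When all the branch points have the same type we obtain the following.

\begin{corollary}
Let $G=\mathrm{SL}_2(2^k)$ with $k$ large, and let $c$ be a nontrivial class of elements of odd order. For all large $b$, the variety $\Hb_b(G,c)$ is irreducible and its resolutions carry at least $(0.7|c|)^b$ linearly independent holomorphic forms of positive degree. So it is not rationally connected.
\end{corollary}

\begin{proof}
The Schur multiplier of $G$ is trivial, so irreducibility is the Conway--Parker theorem \cite{FV}, \cite{Wo}. The rest follows from Theorem \ref{main}(1).
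\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Write $v_0=v$, and let $v_1,v_2$ be the elements attached to $c_1,c_2$. For part (1) take $c_1=c_2=c$. Since $\|v\|\geq1$, we have $|c|\ge1/\eps$.

For $\lambda\ne\dim$ we have $d_\lambda\ge1/\eps$, because the permutation representation on a noncentral class has a nontrivial constituent. By \eqref{plancherel}, $|\lambda(x)|\le\eps\|x\|$. Applying this to $v_i^2-\omega=(v_i^\perp)^2$ gives $|\lambda(v_i)|\le\eps$. The Cauchy--Schwarz inequality gives $\|v_i^\perp v_j^\perp\|\le\eps$.

The $v_i^\perp$ themselves may have large norm, so we use a second norm on $K^\perp$:
\[
|x|=\min\Big\{\sum|s_i|+\|z\|\ :\ x=\sum_{i=0}^2s_iv_i^\perp+z\Big\}\le\|x\| .
\]
The preceding estimates say that
\begin{equation}\label{product}
\|xy\|\le\eps\,|x|\,|y|\qquad(x,y\in K^\perp).
\end{equation}

We may include disconnected covers in all Euler characteristics below. Indeed, let $\Gamma$ be a proper subgroup of $G$. Decomposing the permutation character of $G/\Gamma$ gives $|c\cap\Gamma|/|c|\le[G:\Gamma]^{-1}+\eps\le2\eps$. So the disconnected covers give a local system of rank $O_G((2\eps|c|)^b)$. By Proposition \ref{krr} and Lemma \ref{mass} they contribute $O_G((C\eps|c|)^b)$, which is negligible. (For part (1), first pull back to $\M_{0,b+1}$; this does not change the cohomology.)

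\subsection{The recursion}
Let $\cX$ be the space of series $x=\sum x_jz^j$, and $\cY$ the space of sequences $y=(y_j)$, with entries in $K$ and finite norms
\[
\|x\|=\sum_j\|x_j\|\frac{10^j}{j!},\qquad\|y\|=\sup_j\|y_j\|\frac{j!}{10^j}.
\]
They are paired by $\langle x,y\rangle=\sum(x_j,y_j)$.

In all generating functions, a stratum with $k$ unordered marked points has weight $(t/|c|)^k/k!$, and we sum over $\sigma\in S_k$. A rooted stratum contributes $\int_Z\td(Z)[X,\gamma\prod E_o]\in K$. We use three such functions.
\begin{itemize}
\item $y_j(t)$ is the sum over strata whose root lies on a head, with $\psi^j$ inserted at the root.
\item $T(t)$ is the sum over closed stems, including the factor of the attaching node. It is a series in the cotangent class $z$ of the adjacent head.
\item $P(t)$ is the sum over the ways of joining two heads, either by a node or by an open stem. By Lemma \ref{trace} it is a series $\sum P_{ij}z^iz'^j$ of operators on $K$. We put $Py=\sum z^iP_{ij}y_j$.
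\end{itemize}
A special point of a head is a marked point, or leads to a closed stem, or leads to another head. So (G2) and Proposition \ref{head} give
\begin{equation}\label{system}
x=tv+T+Py,\qquad y=Y(x,u),\qquad\Psi(u)=\hat x(u).
\end{equation}
This system has a unique formal solution that vanishes at $t=0$.

Call $x\in\cX$ \emph{negligible} if $\|x\|=O(1)$ and $\|x^0\omega\|=O(\eps)$. Call $y\in\cY$ \emph{nearly scalar} if $\|y\|=O(1)$ and $\|y^\perp\|=O(\eps)$.

\begin{proposition}\label{small}
For $|t|<3$, the series $T(t)\in\cX$ and $P(t):\cY\to\cX$ converge and have norm $O(1)$. The element $T(t)$ is negligible, and $P(t)$ maps nearly scalar elements to negligible ones. For $|t|<2$ the same holds for their first two derivatives.
\end{proposition}

\begin{proof}
Apply Lemma \ref{trace} along the chain of a stem with $k\geq2$ marked points. The modules $B$ together account for at most $\lfloor k/2\rfloor$ of these points. With Lemma \ref{mass}, the coefficient of $t^k$ in $P$ therefore has norm at most $C^k|c|^{-\lceil k/2\rceil}$. So the open stems contribute $O(\eps)$ in total.

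The module at the far end of a closed stem is $\one$ or $V$, and $\|\one\|\le\|V\|\le\eps|c|^2$. So the coefficient of $t^k$ in $T$ has norm at most $C^k\eps|c|^{2-\lceil k/2\rceil}$. The terms with $k\ge3$ contribute $O(\eps)$. Two terms remain.

The first is $P(0)$, a node between two heads. In terms of Bernoulli polynomials, \eqref{edge} is
\[
\sum_{n\ge0}\frac{B_{n+1}(1-\alpha)}{(n+1)!}\,(-z-z')^n .
\]
The coefficients have mean zero on $[0,1]$, and their suprema and variations are uniformly bounded. So $P(0)$ is bounded, and \eqref{equi} gives the claim.

The second is the closed stem with two marked points, which are exchanged by $\gamma$. Let $\beta$ be the braiding of $V\otimes V$, so that $\theta=\beta^2$. Then $\gamma$ is $\beta$ divided by a fixed branch of the square root of $\beta^2$. The coefficient of $t^2z^j$ is thus $|c|^{-2}[V\otimes V,f_j(\beta)]$, where $f_j$ is an odd function on the unit circle whose supremum and variation are at most $C^{j+1}$. Its norm is at most $C^{j+1}\|v^2\|$.

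The operator $\beta$ permutes the basis $c\times c$. Since $f_j$ has mean zero, the trace of $f_j(\beta)$ on each orbit is at most $\operatorname{Var}(f_j)$ in absolute value. By \eqref{equi}, the number of orbits is at most
\[
\dim\ker(\theta-1)=|c|^2\big(1_{\alpha=0}\,v^2\big)^0\le2\eps|c|^2 .
\]
So this term is negligible too. The statement about derivatives follows from Cauchy's estimate.
\end{proof}

\subsection{Reduction to one equation}
Write $x=tv+\xi$ and $u=w\omega+u^\perp$, and regard $(t,w)\in\Omega_0$ as independent variables. Leaving aside the $\omega$-component of its last equation, \eqref{system} reads
\begin{equation}\label{fixed}
\xi=T+P\,Y(x,u),\qquad
u^\perp=tv^\perp+\xi_0^\perp+\sum_{i\ge1}\frac{\xi_i^\perp(u^\perp)^i}{i!}-\sum_{i\ge2}\frac{(u^\perp)^i}{i!^2}.
\end{equation}

\begin{proposition}\label{solve}
The system \eqref{fixed} has a holomorphic solution on $\Omega_0$ which vanishes at the origin. For this solution $\xi$ is negligible, $y=Y(x,u)$ is nearly scalar, and $\|u^\perp-tv^\perp\|=O(1)$.
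\end{proposition}

\begin{proof}
Consider the set
\[
\|\xi^0\omega\|\le1,\qquad\|\xi^\perp\|\le C_1,\qquad|u^\perp|\le C_1+3 .
\]
The component $Y^0$ is an affine function of $\xi^0$, bounded independently of $C_1$. Every monomial of $Y^\perp$ has at least two factors in $K^\perp$. So, by \eqref{product}, $Y^\perp$ and its differential have norm $O_{C_1}(\eps)$. The same is true of the two sums in \eqref{fixed}.

By Proposition \ref{small}, the right sides of \eqref{fixed} map the set into itself, for a suitable absolute $C_1$ and small $\eps$. The new value of $\xi^0\omega$ is $O(\eps)$. In the variables $(\xi^0,\xi^\perp,u^\perp)$, the differential of this map is bounded, and strictly lower triangular up to $O(\eps)$. Hence the third iterate is a contraction. Its fixed point has the stated properties.
\end{proof}

The remaining equation is
\[
\Phi(t,w):=t+\widehat{\xi^0}(w)-\Psi(w)=0,
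\]
which has the form required in Lemma \ref{transfer}. Substituting its solution $w(t)$ gives the formal solution of \eqref{system}, by uniqueness.

We also need the derivative $H=\partial Y/\partial x$, which is symmetric for $\langle\,,\rangle$:
\[
(H\tilde x)_j=\sum_i\frac{\tilde x_i\,u^{i+j+1}}{i!\,j!\,(i+j+1)} .
\]
On solutions of \eqref{system} we have $\partial Y/\partial u=0$. So there $H$ is the total derivative of $y$ with respect to $x$, that is, the generating function of a head with two distinguished special points.

\begin{lemma}\label{two}
Let $n,n'$ be negligible. On $\Omega_0$ the operator $1-PH$ is invertible, $H(1-PH)^{-1}(v_j+n')$ is nearly scalar, and
\[
\big\langle v_i+n,\ H(1-PH)^{-1}(v_j+n')\big\rangle=w+t\,(v_i^\perp v_j^\perp,v^\perp)+O(\eps).
\]
The same holds for any operator with the properties of $P$ in Proposition \ref{small}.
\end{lemma}

\begin{proof}
By \eqref{product}, $H$ maps the $v_i$ and the unit ball of $\cX$ to nearly scalar elements. It maps negligible elements to elements of norm $O(\eps)$. Hence $\|(PH)^2\|=O(\eps)$, and $(1-PH)^{-1}(v_j+n')$ is $v_j$ plus a negligible element.

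The pairing of a negligible element with a nearly scalar one is $O(\eps)$. By the symmetry of $H$, the left side is therefore
\[
\langle v_i,Hv_j\rangle+O(\eps)=w+(v_i^\perp v_j^\perp,u^\perp)+O(\eps).
\]
Finally $\|v_i^\perp v_j^\perp\|\le\eps$ and $\|u^\perp-tv^\perp\|=O(1)$.
\end{proof}

\subsection{The arithmetic genus}
Put
\[
F(t)=|G|^2\sum_{b\ge3}\chi(N_b/S_b,\cO)\,(t/|c|)^b,
\]
and let $F_\emptyset$ be the part coming from strata without heads.

We claim that $F_\emptyset$ converges for $|t|<2$. Having a head is constant on each component of the fixed locus of $\sigma$, because a node on a head can be smoothed equivariantly only if it lies on a second head. So $F_\emptyset$ is a sum of Lefschetz contributions of whole components.

The forgetful map $f:\M_{0,b+1}\to\M_{0,b}$ has $Rf_*\cO=\cO$. By the functoriality of the Lefschetz formula \cite{BFQ}, we may therefore compute $F_\emptyset$ from $f^*\cE$, on the rooted strata lying over these components. Such a rooted curve either has no head, or has a single head, which carries the root and two other special points. By Lemma \ref{trace}, its traces are $O_G(|c|^{b/2}\prod\sup|f_o|)$. The claim now follows from Lemma \ref{mass}.

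Differentiating $F$ amounts to choosing a marked point. This point lies on a head, on a closed stem, or on an open stem, which has two orientations. Denoting derivatives in $t$ by dots, we get from (G1)
\[
\dot F-\dot F_\emptyset=\langle v+\dot T,y\rangle+\tfrac12\langle\dot Py,y\rangle .
\]
From \eqref{system} we have $\dot y=H(1-PH)^{-1}(v+\dot T+\dot Py)$. Therefore
\[
\ddot F-\ddot F_\emptyset=\langle v+\dot T+\tfrac12\dot Py,\dot y\rangle
+\tfrac12\langle\dot P\dot y,y\rangle+\langle\ddot T+\tfrac12\ddot Py,y\rangle .
\]
The right side is the restriction to $w=w(t)$ of a holomorphic function on $\Omega_0$. By Lemma \ref{two}, its first term is $w+O(\eps)$ plus a constant multiple of $t$. The other terms are $O(\eps)$ by Proposition \ref{small}.

Lemma \ref{transfer} now gives the asymptotic formula in Theorem \ref{main}(1). The constants $\tau$ and $A$ are real because Euler characteristics are real. They are positive for small $\eps$, by the last sentence of that lemma.

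\subsection{The geometric genus}
Let $\pi:N\to\M_{0,b+2}$ be the cover attached to $(G,c;c_1,c_2)$, or an $S_b$-stable union of its components. Put $n=\dim N=b-1$ and $\cE=\pi_*\cO_N$.

Call a boundary divisor \emph{separating} if its node separates $p_1$ from $p_2$. Let $\cE'\subset\cE$ be the extension whose residues lie in $(0,1]$ along the separating divisors. For a separating divisor $D_I$, let $\cE'_I$ be the extension with this convention along all the separating divisors except $D_I$. Put $\mathcal Q=\bigoplus_I\cE'_I/\cE'$.

\begin{lemma}\label{vanishing}
We have
\[
p_g(N/S_b)\ge(-1)^n\big(\chi^{S_b}(\cE')+\chi^{S_b}(\mathcal Q)\big),
\]
where $\chi^{S_b}$ is the Euler characteristic of the invariant cohomology.
\end{lemma}

\begin{proof}
The sum $D$ of the separating divisors has class $\psi_{p_1}+\psi_{p_2}$, which is nef and big. Let $B$ be its reduced preimage, so that $\cE'=\pi_*\cO_N(-B)$. Locally $N$ is a simplicial toric variety and $B$ is part of its toric boundary. So $(N,B-\eta\pi^*D)$ is klt for small rational $\eta>0$. By Kawamata--Viehweg vanishing and Serre duality, $H^i(\cE')=0$ for $i<n$.

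A separating divisor $D_I$ is a product of two moduli spaces. The other separating divisors cut out on it the sum of the divisors of the same kind on the two factors, which is again nef and big. The same argument on the reduced preimage of $D_I$ gives $H^i(\mathcal Q)=0$ for $i<n-1$.

The sheaf $\mathcal Q$ injects into $\cE/\cE'$ with cokernel supported in dimension at most $n-2$. So $H^{n-1}(\mathcal Q)$ surjects onto $H^{n-1}(\cE/\cE')$, and the sequence
\[
H^{n-1}(\mathcal Q)\to H^n(\cE')\to H^n(\cE)
\]
is exact. Take $S_b$-invariants.
\end{proof}

We apply the lemma to the connected covers. As noted above, we may compute its right side with all covers.

In Proposition \ref{krr}, the choice of convention along $D_I$ affects only the strata contained in $D_I$. It does so through a function of the twist at the corresponding node. At every separating node, take $1-s$ times the function for $(0,1]$ plus $s$ times the function for $[0,1)$. Let $L(t,s)$ be the resulting generating function, multiplied by $|G|^2/(|c_1||c_2|)$. Since $\gamma$ fixes every separating node,
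\begin{equation}\label{L}
L(t,0)+\partial_sL(t,0)=\frac{|G|^2}{|c_1||c_2|}\sum_b\big(\chi^{S_b}(\cE')+\chi^{S_b}(\mathcal Q)\big)(t/|c|)^b .
\end{equation}

Let $|s|\le1$, and consider the chain of components from $p_1$ to $p_2$. If it contains no head, then the whole curve has none. By Lemmas \ref{trace} and \ref{mass}, these terms converge for $|t|<2$.

Otherwise, cut the chain at its heads. The branches which leave the chain contain no separating node, so each of these heads contributes the operator $H$. The sum of these terms is
\[
\big\langle v_2+T_2,\ H(1-P_sH)^{-1}(v_1+T_1)\big\rangle .
\]
Here $P_s$ is $P$ with the modified functions at the separating nodes, and $T_i$ is the similarly modified sum over closed stems ending at $p_i$.

The coefficient of $t^k$ in $T_i$ vanishes for $k<2$, and has norm at most
\[
C^k\|v_i\|\,|c|^{-\lceil k/2\rceil}\le C^k\eps|c|^{1-\lceil k/2\rceil}.
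\]
So $T_i=O(\eps)$. The estimates for open stems are unchanged. At a node between two heads we have changed the coefficient functions only at $\alpha=0$, by bounded amounts. So $P_s$ satisfies Proposition \ref{small}.

By Lemma \ref{two}, the displayed pairing is $w+t(v_1^\perp v_2^\perp,v^\perp)+O(\eps)$, uniformly in $s$. By Cauchy's estimate, its derivative at $s=0$ is $O(\eps)$. Hence, up to a function holomorphic for $|t|<2$, the series \eqref{L} equals $g(t,w(t))$ with $g=w+O(\eps)$. Lemmas \ref{transfer} and \ref{vanishing} give Theorem \ref{main}(2). \qed

\appendix

\section{Simple groups}\label{app:groups}

We prove Proposition \ref{groups}. Let $G$ run through non-abelian simple groups with $|G|\to\infty$. The least dimension $d(G)$ of a nontrivial irreducible representation tends to infinity, by Jordan's theorem. The probability that a fixed nontrivial word takes the value $1$ tends to zero \cite{DPSS}. Applied to the words $x^{m!}$, this gives $o(G)\to0$. So $G$ is eventually $\eps$-generic.

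Next we check that
\begin{equation}\label{eta}
\sum_{h^G\ne\{1\}}|h^G|^{-2}\to0 .
\end{equation}
A group of Lie type of rank $r$ with field parameter $q$ has $O(q^r)$ classes \cite{FG}. Each nontrivial class has size greater than $d(G)$, and $d(G)\ge q^r/C$ by \cite{LS}. This proves \eqref{eta} for these groups.

In $A_n$ there are at most $2^{s+1}$ classes of elements moving $s$ points. Each has size at least
\[
\frac{n!}{2\,(n-s)!\,s^{s/2}}\ge\tfrac12(\sqrt n/e)^s .
\]
So the sum is at most $8\sum_{s\ge3}(2e^2/n)^s$, which tends to zero.

Let $\lambda_\phi$ be the homomorphism attached to $h=1$ and a character $\phi$ of $G$. Separating the terms with $h=1$ in the norm gives
\begin{equation}\label{mix}
\|v^2-\omega\|^2\le\sum_{\phi\ne1}\phi(1)^2|\lambda_\phi(v)|^4+\frac{|G|}{|c|^4}\sum_{h\ne1}|c\cap C_G(h)|^3 .
\end{equation}

Suppose that $|c|\ge\delta|G|$. Then $\sum_\phi\phi(1)^2|\lambda_\phi(v)|^2=|G|/|c|\le1/\delta$. So the first term of \eqref{mix} is at most $(\delta\,d(G))^{-2}$. The second is at most $\delta^{-4}$ times the sum in \eqref{eta}. Moreover $V$ is a sum of at most $|G|$ distinct simple modules, so $\|v\|/|c|\le|G|^{3/2}/|c|^2\to0$.

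Now let $G=\mathrm{SL}_2(q)$ with $q$ even, and let $c$ be a nontrivial class of odd order. Then $|c|=q(q\pm1)$. There are $q$ nontrivial irreducible characters. They have degree at least $q-1$, and absolute value at most $2$ on $c$. Also $|c\cap C_G(h)|\le2$ for $h\ne1$. So \eqref{mix} is $O(1/q)$, and so is $\|v\|/|c|=|G|/|c|^2$. \qed

\section{Integrals over the strata}\label{app:mass}

We prove Lemma \ref{mass}. Take the point $k+1$ as the root. Let $Z$ be a stratum, and choose one irreducible component in each $\gamma$-orbit of components of its general curve. For such a component, let $a$ be the length of its orbit and $m$ the order of $\gamma^a$ on it. Call $0$ the special point that faces the root. If $m\ge2$, call $\infty$ the other fixed point of $\gamma^a$. The remaining special points form $l\ge1$ free orbits of size $m$.

The stratum $Z$ is a product of factors $Z'$, one for each chosen component. Counting special points gives
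\begin{equation}\label{size}
\sum aml\le Ck .
\end{equation}

\emph{The factors $Z'$.} If $m=1$, then $Z'=\M_{0,l+1}$. If $m\ge2$ and $\infty$ is not special, we mark it, which replaces $Z'$ by a birational model. For $m\ge2$, passing to the quotient curve defines a map $Z'\to\M_{0,l+2}$ of degree $m^{l-1}$. The cotangent classes $\bar\psi$ of the target pull back to $\psi$ at the free orbits, and to $m\psi$ at $0$ and $\infty$. For $m=1$ put $\bar\psi=\psi$.

Call a nef class $\nu$ on $Z'$ \emph{bounded} if $\bar\psi-\nu$ is pseudo-effective for some $\bar\psi$. Intersection numbers of nef classes are monotone, and those of the $\bar\psi$ on the target are multinomial coefficients. So for bounded classes $\nu_i$,
\begin{equation}\label{multinomial}
0\le\int_{Z'}\prod_i\nu_i^{n_i}\le\frac{m^l\,l!}{\prod_in_i!}.
\end{equation}
Define the \emph{size} of a series $\sum f_{\mathbf n}\prod\nu_i^{n_i}$ in bounded classes to be $\sum\sup_\alpha|f_{\mathbf n}|/\prod n_i!$. By \eqref{multinomial}, the mass of $Z$ is at most $\prod m^ll!$ times the product of the sizes of the factors of the integrand.

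\emph{The Todd class.} Forget the free orbits one at a time, until two remain if $m=1$, or one if $m\geq2$. The space with an orbit present is log \'etale over the $m$-fold fibre product of the universal curve of the space without it. So the relative logarithmic cotangent bundle is a sum of $m$ line bundles, permuted cyclically. Their common class $\nu$ on $Z'$ is the pullback of a cotangent class under a forgetful map, and so it is bounded. By \eqref{cyclic}, each step contributes $\nu/(e^{am\nu}-1)$, which has size at most $e^{am}$.

For $m\ge2$ we end at an isolated fixed point of $\M_{0,m+2}$, which contributes $1/m$. If we marked $\infty$, we must also multiply by $1-\eta e^{a\psi_\infty}$ with $|\eta|=1$. Thus the factor of $\td(Z)$ on $Z'$ has size at most $e^{Caml}$.

\emph{The nodes.} If $\zeta$ has order $M$, Cauchy's estimate bounds the coefficient of $D^n$ in \eqref{edge} by $(CM)^{n+1}$. Consider a node joining a component with data $(a,m)$ to a component further from the root with data $(a',m')$.

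If the node lies in a free orbit, then its orbit has length $a'$ and $M=m'$. Its factor has size at most $e^{Ca'm'}$.

If the node is the point $\infty$, then $a'=a$, $M\le mm'$ and $D=-a(\bar\psi/m+\bar\psi'/m')$. Its factor has size at most $e^{Ca(m+m')}$.

At a formal node joined to a head we have $a=1$ and $M=m\le k$. There the coefficient of $z^i$ has size at most $(Ck)^ie^{Cm}$.

Together with \eqref{size}, these bounds give
\[
\mass(Z)\le C^k\prod m^ll!,\qquad\mass_{ij}(Z)\le C^k(Ck)^{i+j}\prod m^ll! .
\]

\emph{The number of strata.} Starting from the root, order the free orbits on each component that we reach, choose a point in each of them, and continue through the chosen points and through $\infty$. There are $\prod m^ll!$ such sets of choices. They make the quotient of the dual tree into a planar rooted tree with $O(k)$ vertices and leaves. Decorate this tree with the orders $m$, the angles of rotation, and the positions of the points $\infty$ and of the point $k+2$, if present. By \eqref{size} there are at most $C^k$ decorated trees.

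The choices also give an ordering of the $k$ permuted points. The decorated tree and this ordering determine $\sigma$, $Z$ and the choices. Hence
\[
\sum_{\sigma}\sum_Z\prod m^ll!\le C^kk!,
\]
and the lemma follows. \qed

\end{document}
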